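# The Fundamental Local Equivalence at Every Non-critical Level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fundamental local equivalence of quantum geometric Langlands for every simple group and every non-critical level. More precisely, we identify the Kazhdan–Lusztig category of a group with the twisted Whittaker category of the dual affine Grassmannian, as unital factorization categories. This settles a conjecture of D. Gaitsgory and J. Lurie for these groups.

## 1 Introduction

### 1.1 What is Proved in This Paper

The geometric Langlands correspondence rests on the Satake equivalence. Most of the Satake category disappears when the level is deformed, so the quantum theory needs a different local foundation. Gaitsgory and Lurie proposed one.

Let $G$ be a simple group over $\mathbb C$ of any isogeny type, $\check G$ its Langlands dual, and $r$ the lacing number. Let $\kappa\neq0$ be a critically shifted level and put $\check\kappa=1/(r\kappa)$. On a smooth curve $X$ there are two factorization categories:

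- the Kazhdan–Lusztig category $\mathrm{KL}_\kappa(G)$ of representations of $\hat{\mathfrak g}_\kappa$ that are integrable over the arc group $\mathcal L^+G$;
- the category $\mathrm{Whit}_{\check\kappa}(\check G)$ of $\check\kappa$-twisted Whittaker D-modules on $\mathrm{Gr}_{\check G}$.

The *fundamental local equivalence* (FLE) is the assertion that they agree. It appears as [Ga1, Conjecture 0.10], and Chen and Fu state it for all levels in [CF, §1.5]. Call $\kappa$ *negative* if $\kappa\notin\mathbb Q_{\ge0}$ and *positive* if $\kappa\in\mathbb Q_{>0}$.

**Theorem 1.1.1 (Main Theorem).** *For every $\kappa\ne0$ there is an equivalence of unital factorization categories*
$$\mathrm{FLE}:\ \mathrm{KL}_\kappa(G)\simeq \mathrm{Whit}_{\check\kappa}(\check G).$$
*If $\kappa$ is negative, it intertwines the Drinfeld–Sokolov functors on the two sides. At each point of $X$ it is then $t$-exact and matches standard and costandard objects.*

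The earlier results are as follows.

- For irrational $\kappa$, the conjecture goes back to Gaitsgory's work [Ga1]. A comparison across collisions of points, again for irrational $\kappa$, is part of the recent preprint [OAI].
- Campbell, Dhillon and Raskin [CDR] proved an equivalence of the fibers at one point, for levels whose denominator avoids the bad primes. It does not address factorization.
- Chen and Fu [CF] proved the factorizable statement for a torus. Gaitsgory and Lysenko [GL] proved a variant involving the small quantum group.
- The excluded values $\kappa=0$ and $\kappa=\infty$ are the critical FLE [GLC2] and the geometric Casselman–Shalika formula [FGV].

To our knowledge, the factorizable statement was open at every nonzero rational level. Its Betti counterpart is stated as a conjecture in [Bo]. The factorization structure is what makes the FLE usable in global arguments.

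### 1.2 Proof via W-algebras

Positive levels follow from negative ones by duality, so let $\kappa$ be negative. Feigin–Frenkel duality identifies the W-algebras of $(\mathfrak g,\kappa)$ and $(\check{\mathfrak g},\check\kappa)$; call this algebra $\mathcal W$. Drinfeld–Sokolov reduction gives two factorization functors
$$\mathrm{KL}_\kappa(G)\xrightarrow{\ \Psi\ }\mathcal W\text{-mod}\xleftarrow{\ \Phi\ }\mathrm{Whit}_{\check\kappa}(\check G).$$
Compatibility of the FLE with these functors is Gaitsgory's proposal; see [AF, §2.3]. The common target is also used in [OAI], where the argument relies on the semisimplicity available at irrational level.

At rational level neither category is semisimple. We use the following property instead:

> On hearts, $\Phi$ is fully faithful and its image is closed under subobjects.

We prove this over a base on which *both the points and the level vary*. A flat family of $\mathcal W$-modules embeds in its generic fiber. There the points are distinct and the level is irrational, so a theorem of Arakawa and Frenkel places the reductions of Weyl modules in the image of $\Phi$. Closure under subobjects then puts the whole family in the image. This handles rational levels and collisions at once.

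We apply this to the kernel of $\Psi$, which is the reduction of the chiral differential operators on $G$. It lifts through $\Phi$, and the lift is the kernel of the FLE. All objects involved lie in hearts, so the lift is automatically homotopy coherent.

### 1.3 Technical Aspects

1. The sign of the level enters through two computations with the quadratic Casimir (Propositions 4.1.1 and 4.3.1). The first uses a triangular form suggested by the Kostant–Whittaker filtration of [BF]. The second adapts Frenkel's comparison of Verma and Wakimoto modules [Fr].
2. The passage from fibers to families needs a finiteness statement. We obtain it by running Raskin's adolescent Whittaker construction [Ra1] over a base.
3. Comparing highest weight categories through a deformation is an old idea of Jantzen, Soergel and Rouquier; see [Lo] for a recent instance. We need only the resulting inclusion of a lattice in its generic fiber.

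### 1.4 Additional Remarks

**Periodicity.** Tensoring with the determinant line bundle shifts the level of the Whittaker category. Theorem 1.1.1 therefore has the following consequence, which involves only Kac–Moody representations.

**Corollary 1.4.1.** *If $\check\kappa_1-\check\kappa_2$ is an integer multiple of the Killing form of $\check{\mathfrak g}$, then $\mathrm{KL}_{\kappa_1}(G)\simeq\mathrm{KL}_{\kappa_2}(G)$ as unital factorization categories.*

**Quantum groups.** The route to the FLE described in [CF] compares both sides factorizably with $\mathrm{Rep}_q(G)$. We prove neither of these two comparisons, but Theorem 1.1.1 makes them equivalent. We also do not compare our functor with that of [CDR].

## 2 Proof Outline

This section states four intermediate results and deduces the main theorem from them. They are proved in Sections 3–6.

### 2.1 Conventions

**Groups and levels.** Fix dual pinnings, with $T\subset B=TN$ and opposite groups $B^-,N^-$. Normalize the invariant form so that long roots have squared length $2$, and use it to identify $\mathfrak t$ with $\mathfrak t^*$. The unshifted level is $k=\kappa-h^\vee$.

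Twistings are labelled so that global sections of a $\check\kappa$-twisted D-module form a $\hat{\check{\mathfrak g}}_{\check\kappa}$-module. This agrees with [AF, CDR]; the dual parameter is written with a minus sign in [CF]. Loop groups are twisted by the usual power of $\omega_X$, so that the Whittaker character $\psi$ is canonical.

**Categories.** Categories are cocomplete DG categories and functors are continuous, unless we pass to hearts. Gradings are cohomological.

**Factorization.** We use the definitions of [CF, Appendix B] and [GLC2]. A *test pair* is a classical affine scheme $S=\operatorname{Spec}A$ of finite type with a finite subset $\underline x\subset X_{\mathrm{dR}}(S)$. A unital factorization category is determined by its $A$-linear values on test pairs and three operations: base change $g^*$, external product $\boxtimes$ over disjoint subsets, and insertion $\mathrm{ins}$ of extra points.

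A *chart* is a test pair such that:

- $S$ is smooth and connected;
- $\underline x$ consists of generically distinct maps $x_i:S\to X$;
- a coordinate $z$ identifies the formal neighborhood of the graphs with that of $\{\prod_i(z-x_i)=0\}\subset\mathbb A^1_S$.

Charts cover each $X^I$, and every test pair is locally pulled back from a chart. We usually omit the test pair from the notation.

### 2.2 The Two Categories

**Kazhdan–Lusztig side** ([CF, §3], [GLC2, §2]). There is a monadic adjunction
$$\operatorname{Ind}:\operatorname{Rep}(\mathcal L^+G)\rightleftarrows \mathrm{KL}_\kappa:\operatorname{oblv}$$
with $t$-exact monad. The functor $\operatorname{Ind}$ commutes with $g^*$, $\boxtimes$ and $\mathrm{ins}$. Over a chart, the objects $\operatorname{Ind}V$ with $V$ coherent are compact generators.

The factorization category $\mathrm{KL}_{-\kappa}$ is dual to $\mathrm{KL}_\kappa$, and $\operatorname{oblv}$ is dual to $\operatorname{Ind}$. Thus lax-unital factorization functors $\mathrm{KL}_\kappa\to\mathcal E$ are the same as unital factorization algebras in $\mathrm{KL}_{-\kappa}\otimes\mathcal E$. The identity corresponds to the chiral differential operators $\mathscr D$, whose underlying $\hat{\mathfrak g}_\kappa$-module is $\operatorname{Ind}\operatorname{Fun}(\mathcal L^+G)$.

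At a point and at negative level, the Weyl modules $\mathbb V^\lambda=\operatorname{Ind}V^\lambda$ have finite length. Their other composition factors have highest weights $\mu$ with $|\mu+\rho|<|\lambda+\rho|$ [KL]. In particular $\mathbb V^0$ is simple, and at irrational level the heart is semisimple. The contragredients $\mathbb V^{\lambda,\vee}$ are also compact generators, and $R\mathrm{Hom}(\mathbb V^\lambda,\mathbb V^{\mu,\vee})=\delta_{\lambda\mu}\mathbb C$.

**Whittaker side.** Whittaker invariants and coinvariants agree, also over the Ran space ([Ra1, Theorem 2.1.1], [GLC2, §1.3], [Ga2]). We work with coinvariants. It follows that $\mathrm{Whit}_{\check\kappa}$ and $\mathrm{Whit}_{-\check\kappa}$ are dual unital factorization categories; the critical shift is absorbed by the determinant line bundle.

At a point, the relevant orbits are indexed by the dominant weights $\lambda$ of $G$. We write $\Delta^\lambda,\nabla^\lambda,\mathrm{IC}^\lambda$ for the standard, costandard and simple objects.

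### 2.3 Drinfeld–Sokolov Reduction

Let $\mathrm{DS}$ denote semi-infinite cohomology of $\mathcal L\mathfrak n$ twisted by $-\psi$. It is unchanged by $*$-averaging against $\psi$ over compact open subgroups of $\mathcal LN$.

Feigin–Frenkel duality [FF] identifies the reductions of the two vacuum algebras. It holds in families over the level: the Miura maps are injective at every level, so the two W-algebras are the same saturated subalgebra of the Heisenberg algebra (see [AFO, Appendix]).

Let $\mathcal W\text{-mod}$ be the lax factorization category of unital factorization $\mathcal W$-modules. It has a $t$-structure for which the forgetful functor is $t$-exact and conservative. Its heart consists of chiral $\mathcal W$-modules, whose subobjects and morphisms are detected by the action of the modes of $\mathcal W$ ([BD, §3.4], [GLC2, Appendices B–D]).

A lax-unital functor upgrades to a strictly unital functor to modules over the image of the unit (loc. cit.). Applying this to $\mathrm{DS}$ and to $\mathrm{DS}\circ\Gamma(\mathrm{Gr}_{\check G},-)$, we obtain strictly unital factorization functors
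$$\Psi:\mathrm{KL}_\kappa(G)\to\mathcal W\text{-mod},\qquad \Phi:\mathrm{Whit}_{\check\kappa}(\check G)\to\mathcal W\text{-mod}.$$

In the notation of [AF], $\Psi(\mathbb V^\lambda)=T^\kappa_{\lambda,0}$ and $\Phi(\nabla^\lambda)=\check T^{\check\kappa}_{0,\lambda}$.

**Theorem 2.3.1** ([AF, §2.3]). *The modules $\Psi(\mathbb V^\lambda)$ and $\Phi(\nabla^\lambda)$ form flat families over the level and have the same character. They are isomorphic at irrational level.*

Their lowest conformal weight is $h_\lambda$, and it occurs once. Here
$$h_\mu=\frac{|\mu+\rho|^2-|\rho|^2}{2\kappa}-\langle\mu,\check\rho\rangle .$$

### 2.4 The Intermediate Results

Let $\kappa$ be negative.

**Proposition 2.4.1.** *For every representation $V$ of $\mathcal L^+G$ over a test pair, $\Psi(\operatorname{Ind}V)$ lies in the heart. It is finitely generated if $V$ is coherent.*

**Theorem 2.4.2.** *Over every test pair, $\mathrm{Whit}_{\check\kappa}$ has a right complete $t$-structure, compatible with filtered colimits, such that:*

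1. *$\Phi$ is $t$-exact and fully faithful on hearts, and its image is closed under subobjects.*
2. *Over a chart the category is compactly generated. An object $\mathcal F$ of the heart is compact if $\Phi(\mathcal F)$ is finitely generated.*
3. *External products of objects in the hearts over two charts lie in the heart, on the disjoint locus.*

**Theorem 2.4.3.** *Over a chart, $\Psi(\operatorname{Ind}V)\in\Phi(\mathrm{Whit}_{\check\kappa}^\heartsuit)$ for every flat representation $V$.*

**Theorem 2.4.4.** *At a point, $\Psi(\mathbb V^\lambda)\simeq\Phi(\Delta^\lambda)$ and $\Psi(\mathbb V^{\lambda,\vee})\simeq\Phi(\nabla^\lambda)$.*

### 2.5 Proof of the Main Theorem

Assume first that $\kappa$ is negative.

**Step 1: the kernel over a test pair.** Let $\mathcal E$ be an $A$-linear category with a right complete $t$-structure compatible with filtered colimits. Then $\mathrm{KL}_{-\kappa}\otimes_A\mathcal E$ has such a $t$-structure. Its heart consists of objects of $\mathcal E^\heartsuit$ with an action of the pair $(\hat{\mathfrak g}_{-\kappa},\mathcal L^+G)$, and $t$-exact functors in $\mathcal E$ induce $t$-exact functors. For $\operatorname{Rep}(\mathcal L^+G)\otimes_A\mathcal E$ see [Ra2, §5]; one then passes to modules over a $t$-exact monad.

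By Theorem 2.4.2, $\mathrm{id}\otimes\Phi$ is therefore $t$-exact and fully faithful on hearts. In particular it detects connectivity, and it is conservative on objects bounded below.

Put $\mathscr B=(\mathrm{id}\otimes\Psi)(\mathscr D)$. This is a unital factorization algebra in $\mathrm{KL}_{-\kappa}\otimes\mathcal W\text{-mod}$. By Proposition 2.4.1 it lies in the heart, with underlying module $\Psi(\operatorname{Ind}\operatorname{Fun}(\mathcal L^+G))$.

By Theorem 2.4.3 and base change from a chart, this module is in the image of $\Phi$. Full faithfulness transports the action of $(\hat{\mathfrak g}_{-\kappa},\mathcal L^+G)$. So over each test pair there is an object
$$\mathscr K\in(\mathrm{KL}_{-\kappa}\otimes\mathrm{Whit}_{\check\kappa})^\heartsuit\quad\text{with}\quad(\mathrm{id}\otimes\Phi)(\mathscr K)\simeq\mathscr B,$$
unique up to unique isomorphism.

**Step 2: coherence.** A weak unital factorization algebra structure on $\mathscr K$ is a lax symmetric monoidal section of a fibration. Its structure maps have the form
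$$E=\mathrm{ins}(g_1^*\mathscr K\boxtimes\dots\boxtimes g_n^*\mathscr K)\to\mathscr K,\qquad n\ge0 .$$
By strict unitality, $(\mathrm{id}\otimes\Phi)(E)$ is the image under $\mathrm{id}\otimes\Psi$ of the same expression in $\mathscr D$. That image is connective. Indeed, the three operations preserve induced modules, so they are right $t$-exact, and $\Psi$ is right $t$-exact by Proposition 2.4.1.

Hence $E$ is connective and $\operatorname{Maps}(E,\mathscr K)$ is the set $\operatorname{Hom}(H^0E,\mathscr K)$. So $\mathrm{id}\otimes\Phi$ induces an equivalence on all of these multi-mapping spaces. The structure of $\mathscr B$ therefore lifts uniquely to $\mathscr K$, with all higher coherences.

The base change and factorization maps of $\mathscr K$ become invertible after applying $\mathrm{id}\otimes\Phi$. To see that they are invertible, it suffices to know that their sources are bounded. For base change from a chart this holds because a map to a smooth scheme has finite Tor dimension. General base change follows by two-out-of-three. For factorization it suffices to work over products of charts, where we use Theorem 2.4.2(3).

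Thus $\mathscr K$ defines a lax-unital factorization functor
$$F:\mathrm{KL}_\kappa(G)\to\mathrm{Whit}_{\check\kappa}(\check G),\qquad \Phi\circ F\simeq\Psi .$$

**Step 3: compactness and unitality.** Work over a chart and let $V$ be coherent. The object $F(\operatorname{Ind}V)$ is the derived $\mathcal L^+G$-invariants of $V\otimes\mathscr K$, so it is bounded below. Its image $\Psi(\operatorname{Ind}V)$ lies in the heart and is finitely generated. By Theorem 2.4.2, $F(\operatorname{Ind}V)$ lies in the heart and is compact. So $F$ preserves compact objects.

The map $\mathbf 1\to F(\mathbf 1)$ is a map of bounded objects that $\Phi$ sends to the identity of $\mathcal W$. It is therefore invertible. On each stratum of the diagonal stratification, factorization builds the map $\mathrm{ins}\circ F\to F\circ\mathrm{ins}$ out of this one. So $F$ is strictly unital.

**Step 4: fibers.** Consider one point, over any algebraically closed extension of $\mathbb C$. Objects of finite length are compact, so $F$ sends them to bounded objects. Since $\Psi$ is $t$-exact (Theorem 3.1.1), $F$ is $t$-exact. Theorem 2.4.4 and full faithfulness of $\Phi$ give
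$$F(\mathbb V^\lambda)\simeq\Delta^\lambda,\qquad F(\mathbb V^{\lambda,\vee})\simeq\nabla^\lambda .$$

Suppose $F$ killed the simple quotient of $\mathbb V^\lambda$. Then $\Delta^\lambda$ would be filtered by quotients of objects $\Delta^\mu$ with $\mu\ne\lambda$. This is impossible, because its top is $\mathrm{IC}^\lambda$. So the canonical map $\mathbb V^\lambda\to\mathbb V^{\lambda,\vee}$ stays nonzero, and $F$ induces isomorphisms
$$R\mathrm{Hom}(\mathbb V^\lambda,\mathbb V^{\mu,\vee})\simeq R\mathrm{Hom}(\Delta^\lambda,\nabla^\mu).$$
Each of the four families compactly generates its category. Hence $F$ is an equivalence at one point.

By factorization, $F$ is an equivalence at every geometric point of a chart. By Step 3 and Lemma A.1, it is an equivalence over every chart, hence over every test pair. We set $\mathrm{FLE}=F$.

**Positive levels.** If $\kappa$ is positive, then $-\kappa$ is negative, and the dualities of §2.2 give
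$$\mathrm{KL}_\kappa\simeq\mathrm{KL}_{-\kappa}^\vee\simeq\mathrm{Whit}_{-\check\kappa}^\vee\simeq\mathrm{Whit}_{\check\kappa}.\qquad\square$$

## 3 The BRST Complex in Families

Sections 3–5 concern a single group. We call it $G$ and call its level $\kappa$. The statements about Whittaker categories will be applied to $(\check G,\check\kappa)$.

### 3.1 Adolescent Whittaker Categories

Let $A$ be a Noetherian $\mathbb C$-algebra, let $\kappa\in A^\times$, and let $f\in A[z]$ be monic of positive degree. Let $O$ be the $f$-adic completion of $A[z]$, and put $K=O[f^{-1}]$.

Let $\mathfrak g=\bigoplus\mathfrak g_j$ be the principal grading and $p\in\mathfrak g_{-1}$ the principal nilpotent. Then $\psi(a\otimes u)=(p,a)\operatorname{Res}u\,dz$. Set
$$\mathfrak i_f=\bigoplus_{j>0}f^{-j}\mathfrak g_j(O)\ \oplus\ \bigoplus_{j\ge0}f^{j+1}\mathfrak g_{-j}(O),\qquad d_f=\deg f\cdot\sum_{\alpha>0}\operatorname{ht}\alpha .$$
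The Kac–Moody cocycle vanishes on $\mathfrak i_f$, and $\psi$ is a character of it. Let $I_f$ be the corresponding pro-unipotent group.

Let $\mathrm{Whit}^f$ be the category of $(I_f,\psi)$-equivariant twisted D-modules on the Grassmannian, relative to $A$. Define
$$\Phi^f=\mathrm{DS}\circ\Gamma[-d_f],\qquad a_n=\mathrm{Av}_*[d_{f^n}-d_f]:\mathrm{Whit}^f\to\mathrm{Whit}^{f^n}.$$
Then $\Phi^{f^n}\circ a_n\simeq\Phi^f$.

We use the following results for $A=\mathbb C$ and $f=t$, a local coordinate at one point.

**Theorem 3.1.1** ([Ra1, Theorem 2.7.1 and §7]). *The functor $\mathrm{DS}$ is $t$-exact on $\mathrm{KL}_\kappa$. The functor $\mathrm{DS}[-d_{t^n}]$ is $t$-exact on $(I_{t^n},\psi)$-equivariant modules. The functors $a_n$ are $t$-exact equivalences.*

(The $a_n$ are fully faithful for any category with a loop group action. For the Grassmannian they are essentially surjective, since the relevant orbits are indexed by the dominant coweights for every $n$.)

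**Theorem 3.1.2** (Beilinson–Drinfeld; see [FG, §1]). *At negative level, $\Gamma(\mathrm{Gr}_G,-)$ is $t$-exact.*

### 3.2 Reduction of Induced Modules

Let $\mathcal S\subset p+\mathfrak b$ be the Kostant slice, so that $N\times\mathcal S\simeq p+\mathfrak b$. The next proof is the usual computation of the W-algebra [FB, §15.2], carried out over $A$. Versions at one point appear in [AF] and [Ra1].

**Lemma 3.2.1.**

1. *For a representation $V$ of $G(O)$, the complex $\mathrm{DS}(\operatorname{Ind}V)$ is concentrated in degree $0$. Its cohomology is flat over $A$ if $V$ is, and finitely generated over $\mathcal W$ if $V$ is coherent.*
2. *The complex $\mathrm{DS}(\operatorname{Ind}_{\mathfrak i_f}\psi)$ is concentrated in degree $-d_f$. Its cohomology is generated by one element over $\mathcal W$.*

*Proof.* In (1) we may first assume $V$ coherent. Let $C$ be the BRST complex. Write $b_\alpha,c^\alpha$ for the ghost fields and $\hat J^a$ for the currents with their ghost corrections.

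Let $\mathfrak n_0$ be $\mathfrak n(O)$ in case (1) and $\mathfrak i_f\cap\mathfrak n(K)$ in case (2). Let $U\subset C$ be the inducing representation tensored with the fermionic vacuum attached to $\mathfrak n_0$. It sits in degree $0$, respectively $-d_f$.

The modes of $c^\alpha$ and of $\hat J^a$, $a\in\mathfrak b^-$, generate from $U$ a subcomplex $C_-$. Choose an $A$-linear complement $\mathfrak c$ to $\mathfrak n_0$ in $\mathfrak n(K)$. By the PBW theorem, symmetrization gives an isomorphism of complexes
$$\operatorname{Sym}\big(b(\mathfrak c)\oplus d\,b(\mathfrak c)\big)\otimes_AC_-\simeq C .$$
The first factor has cohomology $A$. So $C_-\to C$ is a quasi-isomorphism.

Filter $C_-$ by assigning degree $j+1$ to the modes of $\hat J^a$ for $a\in\mathfrak g_{-j}$, degree $\operatorname{ht}\alpha$ to the modes of $c^\alpha$, and degree $-\langle\mu,\check\rho\rangle$ to the $\mu$-weight space of $V$. This filtration is exhaustive, bounded below and preserved by $d$. The associated graded is the Chevalley complex of $\mathfrak n_0$ with coefficients in
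$$\operatorname{Fun}(p+\mathfrak b(O))\otimes_AV,\qquad\text{respectively}\qquad \operatorname{Fun}\Big(p+\bigoplus_{j\ge0}f^{-j-1}\mathfrak g_j(O)\Big).$$
Conjugating by $f^{\check\rho}$ and multiplying by $f$ turns the second case into the first, with $V=A$.

Since $N(O)\times\mathcal S(O)\simeq p+\mathfrak b(O)$, the cohomology is $\operatorname{Fun}(\mathcal S(O))\otimes_AV$, in the degree of $U$. The same therefore holds for $\operatorname{gr}H(C_-)$.

The generators $W_i$ of $\mathcal W$ lie in the vertex algebra $V(\mathfrak b^-)$ generated by the $\hat J^a$. Their symbols are the basic invariant polynomials $P_i$. The modes of $W_i$ thus act on the associated graded through the functions $y\mapsto\operatorname{Res}\,uP_i(y)\,dz$, $u\in K$. These generate $\operatorname{Fun}(\mathcal S(O))$, which proves finite generation.

Vanishing for arbitrary $V$ follows by taking filtered colimits. Flatness follows by applying the vanishing to $V\otimes_AM$ for all $A$-modules $M$. $\square$

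Part (1) proves Proposition 2.4.1.

Now take $A=\mathbb C$, $f=t$ and $V=V^\lambda$. The proof embeds $\mathsf T=\Psi(\mathbb V^\lambda)$ in the $V(\mathfrak b^-)$-module $\mathsf M$ induced from $V^\lambda$. Grade $V(\mathfrak b^-)$ by giving $\hat J^a$ degree $j+1$ for $a\in\mathfrak g_{-j}$. Grade $\mathsf M$ compatibly, placing $V^\lambda_\mu$ in degree $\langle\lambda-\mu,\check\rho\rangle$. Then $L_0$ acts on $\mathsf T_n$ by $h_\lambda+n$.

For a module $M$ over either vertex algebra, let $C_1M$ be the span of the $a_{(-n)}m$ with $\deg a>0$ and $n\geq1$.

**Corollary 3.2.2.** *The map $\mathsf T/C_1\mathsf T\to\mathsf M/C_1\mathsf M=V^\lambda$ is a graded isomorphism.*

*Proof.* The source is spanned by homogeneous lifts of the elements $1\otimes v\in\operatorname{Fun}(\mathcal S(O))\otimes V^\lambda$. On such a lift the map evaluates the symbol at $p$, and so returns $v$. $\square$

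## 4 Main Computations

In this section $A=\mathbb C$, there is one point, and $\kappa$ is negative.

Consider a $\mathcal W$-module whose conformal weights lie in $h+\mathbb Z_{\ge0}$ and whose space of weight $h$ is a line. Call it *cyclic* if this line generates it, and *cocyclic* if every nonzero submodule contains this line. Nonzero quotients of Verma modules are cyclic. Nonzero submodules of dual Verma modules are cocyclic.

### 4.1 Reductions of Weyl Modules

**Proposition 4.1.1.** *The module $\mathsf T=\Psi(\mathbb V^\lambda)$ is cyclic.*

*Proof.* For $M=\mathsf T$ or $\mathsf M$, let $B(M)$ be the quotient of $M$ by the elements
$$\sum_{j}\binom{d-1}{j}a_{(j-n)}m,\qquad \deg a=d>0,\quad n\ge1, \tag{1}$$
where $a$ runs through $\mathcal W$, respectively $V(\mathfrak b^-)$. This is the Frenkel–Zhu bimodule [FZ], tensored on the right with the top of the vacuum module. The Zhu algebra acts on it by $a*m=\sum_j\binom{d-1}ja_{(j)}m$. In particular the conformal vector $L$ acts by $L_{-1}+L_0$.

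The Zhu algebra of $V(\mathfrak b^-)$ is $U(\mathfrak b^-)$, and $B(\mathsf M)=V^\lambda$ with its usual action. This is the computation of [FZ, §3] for our grading. The relations (1) reduce to those for the currents. These span the Lie algebra $\bigoplus_j\mathfrak g_{-j}\otimes(1+t)^jt^{-1}\mathbb C[t^{-1}]$, which is complementary to $\mathfrak b^-[[t]]$.

The term of highest degree in (1) is $a_{(-n)}m$. So $M/C_1M$ surjects onto $\operatorname{gr}B(M)$ for the filtration by degree. By Corollary 3.2.2, the map $B(\mathsf T)\to B(\mathsf M)=V^\lambda$ is an isomorphism of filtered spaces.

Since $L$ has degree $2$, it is the sum of its Miura image in the Heisenberg subalgebra and a current $\hat J^y$ with $y\in\mathfrak g_{-1}$. Hence $L$ acts on $V^\lambda$ by $D+y$, where $D$ acts on $V^\lambda_\mu$ by $h_\mu$ and $y$ raises the degree by one.

Suppose $\mathsf T_0$ does not generate. Then for some $n>0$ there is a nonzero functional $\varphi$ on $\mathsf T_n$ that vanishes on the images of all degree-raising modes. Extend it by zero to $\mathsf T$. Every term of (1) is a degree-raising mode applied to $m$, so $\varphi$ descends to $V^\lambda$. There it vanishes in degrees below $n$, and
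$$\varphi\circ(D+y)=(h_\lambda+n)\varphi .$$

Choose a weight $\mu$ of maximal degree $m$ with $\varphi|_{V^\lambda_\mu}\ne0$. Then $m\ge n>0$ and $h_\mu=h_\lambda+n$, that is,
$$2\kappa\,(m-n)=|\lambda+\rho|^2-|\mu+\rho|^2 .$$
The right side is a positive rational number, because $\mu\neq\lambda$ is a weight of $V^\lambda$. So $\kappa\in\mathbb Q_{>0}$, a contradiction. $\square$

### 4.2 Passage to Category O

Let $J$ be the conjugate by $t^{-\check\rho}$ of the preimage of $N^-$ in $G(O)$. Let $\mathcal O_J$ be category $\mathcal O$ for $\hat{\mathfrak g}_\kappa\rtimes\mathbb Cd$ with respect to $J$. Denote its Verma and simple modules by $\mathbb M^\xi$ and $\mathbb L^\xi$. On $\mathcal O_J$, the functor $\pi=\mathrm{DS}[\dim N-d_t]$ is the "minus" reduction.

**Theorem 4.2.1** ([Ar, §7]). *The functor $\pi$ is exact. It sends Verma modules to Verma modules and dual Verma modules to dual Verma modules. The module $\pi(\mathbb L^\xi)$ is simple if the finite part of $\xi$ is antidominant, and zero otherwise.*

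For a dominant coweight $\check\mu$, let $j_{\check\mu,!}$ and $j_{\check\mu,*}$ be the standard and costandard D-modules on the orbit $Jt^{\check\mu}\subset\mathrm{Gr}_G$. On $J$-equivariant objects, $!$- and $*$-averaging to $(I_t,\psi)$ agree up to shift [BBM]. So $\mathrm{Av}_*[\dim N]$ sends these two objects to $\Delta^{\check\mu}$ and $\nabla^{\check\mu}$. Therefore
$$\Phi(\Delta^{\check\mu})=\pi(j_{\check\mu,!}\star\mathbb V^0),\qquad\Phi(\nabla^{\check\mu})=\pi(j_{\check\mu,*}\star\mathbb V^0).\tag2$$
The orbit with $\check\mu=0$ has no other relevant orbit in its closure, so $\Delta^0=\nabla^0$. Hence for $M\in\mathrm{KL}_\kappa$,
$$\Psi(M)=\pi(j_{0,!}\star M)=\pi(j_{0,*}\star M).\tag3$$

Put $\mathbb N^{\lambda,\check\mu}=j_{\check\mu,*}\star\mathbb V^\lambda$. To describe it, conjugate by $t^{-\check\mu}$ and write $\nu=\check\mu+\check\rho$. The group $J$ becomes a group $J'$ with Lie algebra
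$$\mathfrak j'=\bigoplus_{\alpha>0}t^{1-\langle\alpha,\nu\rangle}\mathfrak g_\alpha[[t]]\ \oplus\ t\,\mathfrak t[[t]]\ \oplus\ \bigoplus_{\alpha>0}t^{\langle\alpha,\nu\rangle}\mathfrak g_{-\alpha}[[t]].$$
The orbit becomes the affine space $Y=J'/(J'\cap G(O))$. Its normal space at the base point is
$$E=\mathfrak g((t))/(\mathfrak j'+\mathfrak g[[t]]).$$

The module $\mathbb N^{\lambda,\check\mu}$ is the space of sections of $j_{\check\mu,*}$ tensored with the vector bundle attached to $V^\lambda$. Filter it by the order of normal derivatives. The associated graded is the space of sections of the $J'$-equivariant bundle on $Y$ with fiber
$$\det(T^*_eY)\otimes\operatorname{Sym}E\otimes V^\lambda .\tag4$$

So $\mathbb N^{\lambda,\check\mu}$ lies in $\mathcal O_J$ and has a unique highest weight $\xi$, of multiplicity one. The weight of $\det(T^*_eY)$ is the difference between the standard affine Weyl vector $\hat\rho$ and the Weyl vector $\hat\rho'$ of $J'$. In these coordinates we therefore have
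$$\xi+\hat\rho'=\lambda+k\Lambda_0+\hat\rho .\tag5$$

The finite roots positive for $J'$ are $-\alpha+\langle\alpha,\nu\rangle\delta$ with $\alpha>0$. Their coroots pair with (5) to give $-\langle\lambda+\rho-\kappa\nu,\check\alpha\rangle$, which is negative or irrational. So $\pi(\mathbb L^\xi)\neq0$.

The Verma module $\pi(\mathbb M^\xi)$ is labelled by the Weyl group orbit of $\lambda+\rho-\kappa\nu$. For $\check\mu=0$ its lowest conformal weight is $h_\lambda$. For $\lambda=0$, distinct $\check\mu$ give distinct orbits. Indeed, for rational $\kappa$ these weights are regular dominant, and for irrational $\kappa$ a conjugating element must fix $\rho$.

**Lemma 4.2.2.** *The complex $j_{\check\mu,!}\star\mathbb V^{\lambda,\vee}$ is connective, and its $H^0$ is $(\mathbb N^{\lambda,\check\mu})^\vee$.*

*Proof.* We work equivariantly for $T$ and loop rotation. Put $\ell=\dim Y$. Convolution with $j_{\check\mu,!}$ and $j_{\check\mu,*}$ is translation by $t^{\check\mu}$ followed by $\mathrm{Av}_![-\ell]$ and $\mathrm{Av}_*[\ell]$, respectively. So for $P\in\mathcal O_J$,
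$$R\mathrm{Hom}(j_{\check\mu,!}\star\mathbb V^{\lambda,\vee},P^\vee)=R\mathrm{Hom}(t^{\check\mu}\mathbb V^{\lambda,\vee},P^\vee)[\ell],$$
$$R\mathrm{Hom}(P,\mathbb N^{\lambda,\check\mu})=R\mathrm{Hom}(P,t^{\check\mu}\mathbb V^{\lambda})[\ell].$$

The right sides can be computed among all weight modules of the Kac–Moody algebra. To see this, resolve the source by modules induced from a compact open pro-unipotent subgroup over which both modules are integrable. Continuous and discrete cohomology of its Lie algebra then agree, since each weight involves finitely many cochains.

The contragredient functor is exact and commutes with translation by $t^{\check\mu}$. It therefore identifies the two right sides.

The complex $j_{\check\mu,!}\star\mathbb V^{\lambda,\vee}$ is compact, so it is bounded with cohomology in $\mathcal O_J$. We have shown that it has no negative Ext groups to objects of $\mathcal O_J$, so it is connective. Its $H^0$ corepresents the functor $P^\vee\mapsto\operatorname{Hom}(P,\mathbb N^{\lambda,\check\mu})$, as required. $\square$

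**Corollary 4.2.3.** *The module $\Psi(\mathbb V^{\lambda,\vee})$ is cocyclic.*

*Proof.* Put $\mathbb N=\mathbb N^{\lambda,0}$, so that $\pi(\mathbb N)=\Psi(\mathbb V^\lambda)$ by (3). The map $\pi(\mathbb M^\xi)\to\pi(\mathbb N)$ is nonzero because $\pi(\mathbb L^\xi)\ne0$. It therefore hits the line of conformal weight $h_\lambda$. By Proposition 4.1.1 it is surjective.

So $\pi$ kills the cokernel of $\mathbb M^\xi\to\mathbb N$. The kernel of $\mathbb N^\vee\to\mathbb M^{\xi,\vee}$ has the same composition factors, so $\pi$ kills it too. By (3) and Lemma 4.2.2, $\Psi(\mathbb V^{\lambda,\vee})=\pi(\mathbb N^\vee)$. This embeds in the dual Verma module $\pi(\mathbb M^{\xi,\vee})$. $\square$

### 4.3 Standard Whittaker Sheaves

**Proposition 4.3.1.** *The module $\mathbb N^{0,\check\mu}$ embeds in $\mathbb M^{\xi,\vee}$.*

*Proof.* It suffices to show that the highest weight vector is the only singular vector, up to scalar. We use the coordinates of (4).

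The symbol of a singular vector is an invariant section. It is thus a $(J'\cap G(O))$-invariant element of $\operatorname{Sym}E$. We regard it as a function on
$$E^*=\mathfrak b[[t]]\oplus\bigoplus_{\alpha>0}t^{\langle\alpha,\nu\rangle-1}\mathfrak g_{-\alpha}[[t]].$$
In particular this function is invariant under $N(O)\subset J'$.

Let $Z=E^*\cap\mathfrak b^-[[t]]$. The action map $N(O)\times Z\to E^*$ is dominant modulo every large power of $t$. Indeed, its differential at $(1,h)$ is surjective for regular $h\in\mathfrak t$. So invariant functions restrict injectively to $Z$.

Functions on $Z$ have weights $\gamma-n\delta$, where $\gamma$ is a sum of positive roots and $n>0$ unless the function is constant. Hence a singular vector has weight $\xi+\gamma-n\delta$ for such $\gamma$ and $n$.

The Casimir operator is invariant under the loop group. It therefore acts on $\mathbb N^{0,\check\mu}$ by the same scalar as on $\mathbb V^0$. By (5), this gives
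$$2\kappa n=|\rho+\gamma|^2-|\rho|^2 .$$
The right side is a non-negative rational number. As $\kappa$ is negative, $n=0$. $\square$

**Corollary 4.3.2.** *The module $\Phi(\Delta^{\check\mu})$ is cyclic and $\Phi(\nabla^{\check\mu})$ is cocyclic. They have the same composition factors. The modules $\Phi(\mathrm{IC}^{\check\mu})$ are simple and pairwise non-isomorphic.*

*Proof.* Since $\mathbb V^0$ is self-dual, Lemma 4.2.2 and Theorem 3.1.2 give $j_{\check\mu,!}\star\mathbb V^0=(\mathbb N^{0,\check\mu})^\vee$. By Proposition 4.3.1, this is a nonzero quotient of $\mathbb M^\xi$. The first two claims now follow from (2), Theorem 4.2.1 and $\pi(\mathbb L^\xi)\neq0$.

The functor $\Phi$ is exact by Theorems 3.1.1 and 3.1.2. If it killed $\mathrm{IC}^{\check\mu}$, then $\Phi(\Delta^{\check\mu})$ would be filtered by quotients of Verma modules with other labels. This contradicts its having top $\pi(\mathbb L^\xi)$. So $\Phi(\mathrm{IC}^{\check\mu})$ is nonzero, cyclic and cocyclic. It is therefore the simple module $\pi(\mathbb L^\xi)$. $\square$

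### 4.4 Closure under Subobjects

**Proposition 4.4.1.** *For any finite set of distinct points, $\Phi$ is exact and faithful on $\mathrm{Whit}^{\heartsuit}$. Every submodule of $\Phi(\mathcal F)$ is $\Phi$ of a subobject of $\mathcal F$.*

*Proof.* For several points, the standard, costandard and simple objects are external products. So Corollary 4.3.2 continues to hold. Every object is a union of objects of finite length, and faithfulness follows. It also follows that we may assume $\mathcal F$ has finite length.

A non-split object of length two is a quotient of a standard object or a subobject of a costandard one. Its image is cyclic or cocyclic, hence non-split. So $\Phi$ is injective on $\operatorname{Ext}^1$ between simple objects.

By induction on length, it suffices to treat a simple submodule $P\subset\Phi(\mathcal F)$. Replace $\mathcal F$ by a minimal subobject whose image contains $P$. Let $\mathcal F'$ be a maximal proper subobject. Then $\Phi(\mathcal F)=\Phi(\mathcal F')\oplus P$.

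Suppose $\mathcal F'\ne0$, and choose a maximal proper subobject $\mathcal F''\subset\mathcal F'$. The module $\Phi(\mathcal F/\mathcal F'')$ splits, so $\mathcal F/\mathcal F''$ is semisimple. By Corollary 4.3.2 and Schur's lemma, the image of $P$ comes from a simple subobject of $\mathcal F/\mathcal F''$. Its preimage contradicts the minimality of $\mathcal F$. Hence $\mathcal F'=0$ and $P=\Phi(\mathcal F)$. $\square$

## 5 The Whittaker Category in Families

Let $A$ be a regular ring obtained by localizing a smooth $\mathbb C$-algebra. Suppose the image of $\kappa\in A^\times$ in every residue field $k(\mathfrak p)$ lies outside $\mathbb Q_{\ge0}$.

The Grassmannian is ind-projective and formally smooth over $A$. Relative D-modules on it have the usual $t$-structure, defined through local embeddings of its closed subschemes in smooth $A$-schemes. Since $A$ is regular and $I_f$ is pro-unipotent, the coherent objects of $\mathrm{Whit}^{f,\heartsuit}$ are compact. They generate both $\mathrm{Whit}^f$ and its connective part.

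The algebraic closure of $k(\mathfrak p)$ is abstractly isomorphic to $\mathbb C$, and all our objects are defined over $\mathbb Q(\kappa)$. So the results of Sections 3 and 4 apply to every geometric fiber. On such a fiber, Theorem 3.1.1 removes the multiplicities of the roots of $f$.

Proposition 4.4.1 also descends to $k(\mathfrak p)$. If a submodule $P\subset\Phi(\mathcal F)$ becomes $\Phi(\mathcal H)$ over the algebraic closure, then $P=\Phi(\mathcal H\cap\mathcal F)$.

### 5.1 Exactness and Finiteness

**Proposition 5.1.1.** *The functor $\Phi^f$ is $t$-exact. It sends coherent objects of the heart to finitely generated $\mathcal W$-modules.*

*Proof.* For left $t$-exactness, let $\mathcal F$ be coconnective. The object $R\mathrm{Hom}_{A_{\mathfrak p}}(k(\mathfrak p),\mathcal F_{\mathfrak p})$ is coconnective in the fiber category. Its formation commutes with $\Phi^f$, since $k(\mathfrak p)$ is perfect over $A_{\mathfrak p}$. Now apply fiberwise exactness and Lemma A.2(2).

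Next, $\Gamma$ sends compact D-modules to compact $\hat{\mathfrak g}_\kappa$-modules. It suffices to check this for a D-module induced from a coherent sheaf on a closed subscheme $Y$ projective over $A$. Its sections are obtained by integrating that sheaf against the family $y\mapsto\Gamma(\delta_y)$. Locally on $Y$, this family is a translate of the vacuum module by a point of the loop group, so it is compact. Integration preserves compactness because $Y$ is proper.

Let $\mathcal F$ be coherent and in the heart. The top cohomology of the compact object $\Gamma(\mathcal F)$ is finitely generated. If it lay in positive degree, all its fibers would vanish by Theorem 3.1.2, contradicting Lemma A.2(1). As $\Gamma$ is left $t$-exact, $\Gamma(\mathcal F)$ is a finitely generated $(I_f,\psi)$-equivariant module.

Since $I_f$ is pro-unipotent, $\operatorname{Ind}_{\mathfrak i_f}\psi$ generates the connective part of the category of equivariant modules. So $\mathrm{DS}[-d_f]$ is right $t$-exact there, by Lemma 3.2.1(2). Moreover, a finitely generated equivariant module has a finite filtration by quotients of $\operatorname{Ind}_{\mathfrak i_f}\psi$. The same lemma then shows that its reduction is finitely generated. $\square$

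**Corollary 5.1.2.** *On hearts, $\Phi^f$ is fully faithful and its image is closed under subobjects. An object of the heart with finitely generated image is coherent.*

*Proof.* The first statement follows from Propositions 4.4.1 and 5.1.1 and Lemma A.3. For the second, write $\mathcal F$ as the union of its coherent subobjects. The image of one of them contains all the generators. By faithfulness it equals $\mathcal F$. $\square$

### 5.2 Proof of Theorem 2.4.2

Work over a chart, with $f=\prod(z-x_i)$. We first identify $\mathrm{Whit}$ with $\mathrm{Whit}^f$.

The groups $I_{f^m}\cap N(K)$ exhaust $N(K)$, and each is the intersection of the groups $I_{f^m}\cap I_{f^n}$ over $n\geq m$. Whittaker coinvariants are therefore a double colimit of categories of equivariant objects, indexed by $n\ge m$. Passing to the diagonal, as in [Ra1, §2], gives
$$\mathrm{Whit}\simeq\operatorname{colim}_n\mathrm{Whit}^{f^n}.$$
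We normalize the shifts so that $\Phi$ restricts to $\Phi^f$.

The functor $a_n$ has finite cohomological amplitude, and $\Phi^{f^n}\circ a_n\simeq\Phi^f$. By Proposition 5.1.1 and Corollary 5.1.2, it sends coherent objects of the heart to coherent objects of the heart. So it preserves compactness. It is an equivalence on geometric fibers by Theorem 3.1.1, hence an equivalence by Lemma A.1. Thus $\mathrm{Whit}\simeq\mathrm{Whit}^f$.

Over a chart, (1) and (2) now follow from §5.1. Part (3) holds because $I_{f_1f_2}=I_{f_1}\times I_{f_2}$ on the disjoint locus, and external products of D-modules are $t$-exact.

A general test pair $\operatorname{Spec}A'$ maps locally to a chart. Both $\mathrm{Whit}$ and $\mathcal W\text{-mod}$ are then categories of $A'$-modules in their values on the chart. They inherit the $t$-structures and property (1). An object is connective exactly when its image under $\Phi$ is. So the $t$-structure is independent of all choices and glues. $\square$

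## 6 Deforming the Level

We return to the pair $(G,\check G)$, with $\kappa$ negative.

### 6.1 Proof of Theorem 2.4.3

Let $S$ be a chart. Let $R$ be the local ring of $\mathbb C[\boldsymbol\kappa]$ at $\boldsymbol\kappa=\kappa$, and put $A=\operatorname{Fun}(S)\otimes R$. In every residue field of $A$, the element $\boldsymbol\kappa$ is either $\kappa$ or transcendental over $\mathbb C$. So Section 5 applies to $\check G$ at level $1/(r\boldsymbol\kappa)$.

Consider the module $P=\Psi(\operatorname{Ind}(V\otimes R))$ at level $\boldsymbol\kappa$. It is flat over $A$ by Lemma 3.2.1. It therefore embeds in its geometric generic fiber $P_{\bar\eta}$.

At $\bar\eta$ the points are distinct and the level is irrational. So the induced module is a direct sum of external products of Weyl modules. By Theorem 2.3.1, $P_{\bar\eta}=\Phi^f(\mathcal F_{\bar\eta})$, where $\mathcal F_{\bar\eta}$ is a direct sum of external products of costandard objects.

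Regard $\mathcal F_{\bar\eta}$ as an object of $\mathrm{Whit}^{f,\heartsuit}$ over $A$. By Corollary 5.1.2, $P=\Phi^f(\mathcal F)$ for some subobject $\mathcal F\subset\mathcal F_{\bar\eta}$. By exactness,
$$\Psi(\operatorname{Ind}V)=P/(\boldsymbol\kappa-\kappa)P=\Phi^f\big(\mathcal F/(\boldsymbol\kappa-\kappa)\mathcal F\big).\qquad\square$$

### 6.2 Proof of Theorem 2.4.4

Both $\mathbb V^\lambda$ and $\mathbb V^{\lambda,\vee}$ are quotients of induced modules. The functor $\Psi$ is exact, and the image of $\Phi$ is closed under quotients. So Theorem 2.4.3 gives
$$\Psi(\mathbb V^\lambda)=\Phi(\mathcal F),\qquad\Psi(\mathbb V^{\lambda,\vee})=\Phi(\mathcal F').$$

By Theorem 2.3.1, $\mathcal W$ acts on the lowest lines of $\Psi(\mathbb V^\lambda)$ and $\Phi(\nabla^\lambda)$ by the same character, since this is true at generic level. The second line belongs to $\Phi(\mathrm{IC}^\lambda)$. Hence $\mathcal F$ has top $\mathrm{IC}^\lambda$ by Proposition 4.1.1, and $\mathcal F'$ has socle $\mathrm{IC}^\lambda$ by Corollary 4.2.3.

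For dominant $\mu>\lambda$ we have
$$h_\mu-h_\lambda=\frac{|\mu+\rho|^2-|\lambda+\rho|^2}{2\kappa}-\langle\mu-\lambda,\check\rho\rangle\notin\mathbb Z_{\ge0},$$
because $\kappa$ is negative. So $\mathrm{IC}^\mu$ occurs in neither $\mathcal F$ nor $\mathcal F'$. Consequently $\mathcal F$ is a quotient of $\Delta^\lambda$, and $\mathcal F'$ is a subobject of $\nabla^\lambda$.

By Theorem 2.3.1 and Corollary 4.3.2, the images of all four objects under $\Phi$ have the same character. Thus $\mathcal F=\Delta^\lambda$ and $\mathcal F'=\nabla^\lambda$. $\square$

## Appendix A: Linear Categories

Throughout, $A$ is a Noetherian ring.

**Lemma A.1.** *Let $F$ be an $A$-linear functor between compactly generated categories that preserves compact objects. If $F$ is an equivalence on all geometric fibers, then it is an equivalence.*

*Proof.* The right adjoint is continuous, hence $A$-linear. So the unit and counit commute with base change, and their cones have zero geometric fibers. The residue fields generate the derived category of $A$ under colimits and shifts. Thus an object of an $A$-linear category with zero fibers is zero. $\square$

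**Lemma A.2.**

1. *Let $M$ be a finitely generated module over an algebra in which $A$ is central. If $M\otimes_Ak(\mathfrak p)=0$ for all $\mathfrak p$, then $M=0$.*
2. *Let $A$ be regular of finite dimension, and let $C$ be a complex of $A$-modules. If $R\mathrm{Hom}_{A_{\mathfrak p}}(k(\mathfrak p),C_{\mathfrak p})$ is coconnective for all $\mathfrak p$, then so is $C$.*

*Proof.* (1) Suppose $M\ne0$, and take $\mathfrak p$ minimal over $\operatorname{Ann}_AM$. By finite generation, $M_{\mathfrak p}$ is nonzero and killed by a power of $\mathfrak p$. So its fiber is nonzero.

(2) The Cousin filtration of $C$ is finite. Its graded pieces are sums of the complexes $\operatorname{colim}_nR\mathrm{Hom}(A_{\mathfrak p}/\mathfrak p^n,C_{\mathfrak p})$, which are coconnective. $\square$

**Lemma A.3.** *Let $\Phi$ be an exact, $A$-linear, colimit-preserving functor from a Grothendieck abelian category to $\mathcal W$-modules. Assume that:*

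- *every object is a filtered union of subobjects with finitely generated image;*
- *for every $\mathfrak p$, on objects where $A$ acts through $k(\mathfrak p)$, the functor $\Phi$ is faithful and every submodule of $\Phi(\mathcal F)$ comes from a subobject of $\mathcal F$.*

*Then $\Phi$ is fully faithful, and every submodule of every $\Phi(\mathcal F)$ comes from a subobject of $\mathcal F$.*

*Proof.* Write $\mathcal F[\mathfrak p]$ for the largest subobject killed by $\mathfrak p$.

Suppose $\mathcal F\ne0$, and take $\mathfrak p$ maximal among the annihilators of nonzero subobjects. Then $\mathfrak p$ is prime and $\mathcal F[\mathfrak p]_{\mathfrak p}\ne0$. So $\Phi(\mathcal F)\ne0$, which proves faithfulness.

Let $P\subset\Phi(\mathcal F)$. Divide by the largest subobject of $\mathcal F$ whose image lies in $P$. We may then assume that $P$ contains the image of no nonzero subobject, and we must show that $P=0$.

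If $P\neq0$, choose an associated prime $\mathfrak p$ of $P$. By hypothesis, $P[\mathfrak p]_{\mathfrak p}=\Phi(\mathcal H)$ for a nonzero $\mathcal H\subset\mathcal F[\mathfrak p]_{\mathfrak p}$. Choose $\mathcal F_1\subset\mathcal F[\mathfrak p]$ with finitely generated image and with $0\ne(\mathcal F_1)_{\mathfrak p}\subset\mathcal H$. Some $a\notin\mathfrak p$ multiplies all the generators of $\Phi(\mathcal F_1)$ into $P$. Then $a\mathcal F_1\ne0$ and $\Phi(a\mathcal F_1)\subset P$, a contradiction.

Finally, the graph of a map $\Phi(\mathcal F_1)\to\Phi(\mathcal F_2)$ comes from a subobject of $\mathcal F_1\oplus\mathcal F_2$. By exactness and faithfulness, this subobject projects isomorphically to $\mathcal F_1$. So $\Phi$ is full. $\square$
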